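\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\renewcommand\epsilon\varepsilon
\renewcommand\phi\varphi

\begin{document}

\title{Localisation at every slope for long-range height functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 82B41; secondary 82B20}
\keywords{Localisation, height functions, long-range interactions, gradient Gibbs measures}

\begin{abstract}
We study integer-valued height functions on $\Z^d$ with an arbitrary convex interaction plus a quadratic tail of strength $\epsilon\|x-y\|^{-d-\alpha}$, where $\alpha<d$ and $\epsilon>0$ is as small as one likes. We prove that these models are localised at every slope and every temperature. In dimension $d\geq3$ the tail may have finite variance. Sheffield's conjecture that all slopes are localised therefore holds after an arbitrarily weak perturbation of finite variance; the unperturbed conjecture is not settled here. The result follows from a variance bound of Brascamp--Lieb type, averaged over the domain, which is uniform over all domains, boundary conditions and external fields. This bound fails for $\alpha>d$, even when the associated random walk is transient. We also prove an infrared bound, and construct for every slope a flat state whose mean profile is given by a monotone hull function. At irrational slopes this state has quasi-periodic long-range order.
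\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Height functions on a slope}

A height function model on $\Z^d$ gives a function $h:\Z^d\to\Z$ the formal weight
\[
\exp\Big[-\sum_{\{x,y\}}V_{xy}(h_x-h_y)\Big],
\]
where the potentials $V_{xy}$ are convex. The basic question is whether the model is \emph{localised}, meaning that the heights have bounded fluctuations however far away the boundary is.

For real heights and $V_{xy}''\geq J_{xy}$, the Brascamp--Lieb inequality~\cite{BL} bounds the covariance by the Green function of the random walk with conductances $J_{xy}$. This bound does not depend on the boundary condition, so transience gives localisation at every slope.

For integer heights the known substitutes, such as Gaussian domination and Peierls arguments, are designed for flat surfaces. A tilted surface contains a positive density of steps, and it is no longer symmetric under $h\mapsto-h$. Sheffield~\cite[Section~10.2.2]{S} conjectured that nearest-neighbour models are nevertheless localised at all slopes when $d\geq3$. Lammers and Toninelli~\cite{LT} studied the stronger property of a bound which is uniform over all boundary conditions. They proved such a bound for graph homomorphisms on trees.

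In this article we prove localisation at all slopes, and a uniform bound in spatial mean, for every convex model on $\Z^d$ whose interaction has a tail
\[
V_{xy}''\geq\epsilon\|x-y\|^{-d-\alpha},\qquad \alpha<d.
\]
There is no condition on the temperature, on $\epsilon>0$, or on the symmetries of the potentials and the slope.

\subsection{Why transience is not enough}\label{sec:idea}

Integer heights can fluctuate in a way that real heights cannot. A strictly convex function on $\Z$ may have two adjacent minimisers. A large region may therefore jump up and down by one unit at no cost, however strongly it is tied to its surroundings. Nested regions of this kind produce a large variance which the Green function does not detect (Proposition~\ref{prop:sharp}).

Our proof is built around this effect. Let $h$ and $h'$ be independent samples. Say informally that they \emph{cross} in a cube if, for some integer $k$, the average of $h-h'$ is above $k$ on one subcube and below $k$ on another. We make two observations.
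\begin{enumerate}
\item Up to an additive constant, the variance is a sum over all scales of the amount of crossing. Free jumps by one unit contribute only to the constant, and they do so once rather than once per scale.
\item The long bonds inside a cube can be replaced by springs to a single auxiliary real variable. Given this variable, the averages over the subcubes are almost deterministic, and they increase with it. Two samples are then ordered as their auxiliary variables are, so they hardly cross.
\end{enumerate}
The error in the second observation is $L^{-(d-\alpha)/2}$ for a cube of side $L$. This is summable over dyadic scales when $\alpha<d$.

\subsection{Relation to earlier work}

At slope zero and in dimension $d\geq3$, localisation at all temperatures is classical for the discrete Gaussian model~\cite{FP} and the solid-on-solid model~\cite{BFL}. Peled~\cite{P} proved it for Lipschitz functions in high dimension. The work on trees in~\cite{LT} has been continued in~\cite{AB,HS}.

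For non-zero slopes, Adhikari, Gheissari and Peled~\cite{AGP} recently proved Sheffield's conjecture when the slope vanishes in two coordinate directions in which the interaction is even and at low temperature. They also showed that the steps are then arranged according to a rotation of the circle. Their theorems concern nearest-neighbour models, which ours do not cover. Ours allow all slopes and temperatures.

Long-range height functions have mostly been studied at slope zero~\cite{KH,FZ,G,CDL}; see~\cite{CDFL} for a disordered version. In particular, Garban~\cite{G} derives localisation of the transient discrete Gaussian chain with zero boundary values from the Ginibre inequality. That argument requires a centred measure.

Several ingredients of our proof are old. The use of a hierarchy of blocks for long-range interactions goes back to Dyson~\cite{D}, and the auxiliary variable is a Hubbard--Stratonovich field. The condition $\alpha<d$ and the exponent $d-\alpha$ also appear in Hutchcroft's hierarchical bounds for long-range percolation~\cite{H}. Non-crossing and hull functions come from the Aubry--Mather theory of ground states~\cite{AL}. The comparison of two samples modulo integer shifts is central in~\cite{S}. Our passage from finite to infinite volume follows the martingale argument of~\cite{LT}. The new steps are the two observations in Section~\ref{sec:idea}.

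\section{Definitions and main results}

We write $\|\cdot\|$ for the supremum norm on $\Z^d$, and $f_B:=|B|^{-1}\sum_{x\in B}f_x$ for the average of a function over a finite set. The temperature is absorbed into the potentials.

\subsection{Arbitrary boundary conditions}

\begin{definition}[Slowly decaying couplings]\label{def:J}
A \emph{coupling} is an even summable function $J:\Z^d\setminus\{0\}\to(0,\infty)$. For $j\geq1$ and $k\geq0$, put
\[
\kappa_j:=4^{jd}\min_{0<\|z\|<2^j}J(z),\qquad
\sigma_j:=\sqrt{2^{d+1}/\kappa_j},\qquad
D_k:=\sum_{j>k}(2\sigma_j+\sigma_j^2).
\]
The coupling is \emph{slowly decaying} if $D_0<\infty$.
\end{definition}

The main example is $J(z)\geq\epsilon\|z\|^{-d-\alpha}$ with $0<\alpha<d$. In this case $\kappa_j\geq\epsilon2^{j(d-\alpha)}$, and so
\begin{equation}\label{eq:power}
D_k\leq C(d,\alpha)\,(\epsilon^{-1/2}+\epsilon^{-1})\,2^{-k(d-\alpha)/2}.
\end{equation}

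\begin{definition}[$J$-convex measures]\label{def:convex}
A function $V:\Z\to\R\cup\{\infty\}$ is \emph{convex} if $\{V<\infty\}$ is a non-empty interval on which $V(a-1)+V(a+1)\geq2V(a)$. It is \emph{$c$-convex} if $V(a)-ca^2/2$ is convex. Let $\Lambda\subset\Z^d$ be finite. A probability measure on $\Z^\Lambda$ is \emph{$J$-convex} if it is proportional to
\[
\exp\Big[-\sum_{\{x,y\}\subset\Lambda}V_{xy}(h_x-h_y)-\sum_{x\in\Lambda}U_x(h_x)\Big],
\]
where each $V_{xy}$ is $J(x-y)$-convex and each $U_x$ is $\big(\sum_{y\notin\Lambda}J(x-y)\big)$-convex.
\end{definition}

The potential $U_x$ collects the interaction of $x$ with the exterior of $\Lambda$. It may encode any boundary values, any external field, and any floor or ceiling. The potentials need not be even, finite, or translation-invariant.

\begin{theorem}[Uniform localisation in the mean]\label{thm:uniform}
Let $J$ be slowly decaying. For every finite non-empty $\Lambda\subset\Z^d$ and every $J$-convex measure $\mu$ on $\Z^\Lambda$,
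\[
\frac1{|\Lambda|}\sum_{x\in\Lambda}\Var_\mu[h_x]\leq C_J:=2^{d+1}\big(D_0+\tfrac14\big).
\]
\end{theorem}

The range of exponents cannot be enlarged, and the average over $x$ cannot be removed.

\begin{proposition}[Sharpness]\label{prop:sharp}
Let $J$ be a coupling with $J(z)\leq K\|z\|^{-d-\alpha}$ for some $K,\alpha>0$.
\begin{enumerate}
\item If $\alpha>d$, then $|\Lambda|^{-1}\sum_x\Var[h_x]$ is unbounded over $J$-convex measures.
\item If $d\leq2$ and $\alpha\geq d$, then it is already unbounded for the discrete Gaussian model with coupling $J$, as the domain and the external field vary.
\item For every $\alpha>0$, the single variance $\Var[h_0]$ is unbounded over $J$-convex measures.
\end{enumerate}
\end{proposition}

For power laws in dimensions one and two, uniform localisation in the mean is thus equivalent to transience of the random walk. In dimension $d\geq3$ the walk is always transient, but the threshold remains at $\alpha=d$.

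\subsection{Gibbs measures of a given slope}

Fix convex functions $V_1,\dots,V_d$ and a coupling $J$. A slope $u\in\R^d$ is \emph{admissible} if $V_i(\lfloor u_i\rfloor)$ and $V_i(\lceil u_i\rceil)$ are finite for each $i$. For such a slope, write $\tilde h_x:=h_x-u\cdot x$ and consider the formal Hamiltonian
\begin{equation}\label{eq:H}
H(h):=\sum_{x}\sum_{i=1}^dV_i(h_{x+e_i}-h_x)+\frac12\sum_{\{x,y\}}J(x-y)(\tilde h_x-\tilde h_y)^2.
\end{equation}
The first sum is a general nearest-neighbour convex model. Examples are the solid-on-solid and discrete Gaussian models, Lipschitz functions, monotone functions, and (after an affine change of variables) graph homomorphisms.

\begin{definition}[Gibbs measures and localisation]
Let $\Omega_u$ be the set of $h:\Z^d\to\Z$ such that $V_i(h_{x+e_i}-h_x)<\infty$ and $\sum_{y\neq x}J(x-y)|\tilde h_y|<\infty$ for all $x$ and $i$. For $b\in\Omega_u$ and finite $\Lambda$, let $\gamma_\Lambda(\cdot,b)$ be the probability measure on $\{h:h=b\text{ off }\Lambda\}$ proportional to $e^{-(H(h)-H(b))}$, where the difference is taken term by term.

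A \emph{Gibbs measure} is a probability measure on $\Omega_u$ which is preserved by all kernels $\gamma_\Lambda$. A \emph{gradient Gibbs measure} is defined in the same way on $\Omega_u/\Z$, that is, on heights modulo an additive constant. A gradient Gibbs measure is \emph{localised} if it is the image of a Gibbs measure.
\end{definition}

The plane $u\cdot x$ is subtracted in~\eqref{eq:H} only to make the sums converge. If $\sum_z\|z\|J(z)<\infty$, then it cancels from the kernels because $J$ is even.

\begin{theorem}[Absence of rough phases]\label{thm:smooth}
Let $J$ be slowly decaying and let $\mu$ be a translation-invariant gradient Gibbs measure.
\begin{enumerate}
\item The measure $\mu$ is localised. The fluctuation field
\[
\phi_x:=\lim_{\Lambda\uparrow\Z^d}\Big(h_x-\int h'_x\,\gamma_\Lambda(dh',h)\Big)
\]
exists in $L^2(\mu)$, and $\mu(\phi_x^2)\leq C_J$.
\item For every cube $B$ of side $2^k$, both $\mu(|\phi_B|)$ and $\mu(\phi_B^2)$ are at most $D_k$.
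\end{enumerate}
\end{theorem}

The second statement is an infrared bound. By~\eqref{eq:power}, averages over cubes of side $L$ fluctuate by $O(L^{-(d-\alpha)/2})$ in $L^1$. For $\alpha<2$ this is the order of the fluctuations of the real-valued Gaussian field.

\begin{theorem}[Flat states at every slope]\label{thm:flat}
Let $J$ be slowly decaying. For every admissible slope $u$ there is a translation-invariant gradient Gibbs measure $\mu$ with the following properties.
\begin{enumerate}
\item For all $x,y\in\Z^d$, we have $\mu\big((h_x-h_y-u\cdot(x-y))^2\big)\leq2D_0+\frac12$.
\item Let $B_r:=\{-r,\dots,r\}^d$. Then $h_{B_r}-h_0$ converges in $L^2(\mu)$. Call the limit $\Theta-h_0$. Replacing $h$ by $h_{\cdot+x}$ replaces the offset $\Theta$ by $\Theta+u\cdot x$.
\item Fix the additive constant by requiring $\Theta\in[0,1)$. Then the law of $h$ is a Gibbs measure, and
\[
\mu(h_x\mid\Theta)=f(\Theta+u\cdot x)\qquad\text{for all }x\in\Z^d,
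\]
for some non-decreasing function $f:\R\to\R$ with $f(s+1)=f(s)+1$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Almost every ergodic component of the measure in Theorem~\ref{thm:flat} has slope $u$ and is localised. Hence every admissible slope is localised in the sense of~\cite{AGP}. If $u$ has an irrational coordinate, then $\Theta$ is uniform on $[0,1)$. Conditioning on $\Theta$ then gives a continuum of mutually singular Gibbs measures.
\item Let $d\geq3$, and fix any nearest-neighbour convex model. The coupling $J(z)=\epsilon\|z\|^{-2d+1/2}$ is slowly decaying, and $\sum_z\|z\|^{d-1}J(z)=O(\epsilon)$. A perturbation with arbitrarily small second moment therefore localises all slopes at once. Our constants diverge as $\epsilon\to0$, so we obtain nothing for $\epsilon=0$.
\end{enumerate}
\end{remark}

\section{Two samples hardly cross}

In this section $S\subset\Z^d$ is finite. A \emph{gradient model} on $S$ is a probability measure on $\Z^S/\Z$ proportional to $e^{-H_S}$, where
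\[
H_S(h):=\sum_{\{x,y\}\subset S}V_{xy}(h_x-h_y)
\]
and each $V_{xy}$ is $J(x-y)$-convex. A convex function is bounded below by an affine one, and $J>0$. All height differences therefore have Gaussian tails.

We use the FKG inequality~\cite{FKG} in the following form. Suppose that the weight of $h\in\Z^S$ is a product of single-site factors and of factors $e^{-W(h_x-h_y)}$ with $W$ convex. If the heights are square-integrable, then $\Cov[h_x,h_y]\geq0$ for all $x,y\in S$. Indeed, such a weight satisfies the lattice condition, and one reduces to a finite lattice by restricting to $|h|\leq M$ and letting $M\to\infty$.

\begin{lemma}[The auxiliary variable]\label{lem:aux}
Let $B\subset S$ and $\kappa>0$ satisfy $J(x-y)\geq\kappa/|B|^2$ for all distinct $x,y\in B$. Sample $h$ from a gradient model on $S$, let $Z$ be an independent standard normal variable, and put
\[
\xi:=h_B+Z/\sqrt\kappa.
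\]
Fix the additive constant of $h$ by requiring $\xi\in[0,1)$. Then:
\begin{enumerate}
\item For each $x\in S$ there is a non-decreasing function $m_x:\R\to\R$ such that $m_x(s+1)=m_x(s)+1$ and $\E[h_x\mid\xi]=m_x(\xi)$.
\item For any partition of $B$ into sets $B_1,\dots,B_n$ of equal size,
\[
\frac1n\sum_{i=1}^n\E\big[\Var[h_{B_i}\mid\xi]\big]\leq\frac n\kappa.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\in\R$, let $\nu_s$ be the probability measure on $\Z^S$ proportional to
\[
\exp\big[-H_S(h)-\tfrac\kappa2(h_B-s)^2\big].
\]
Up to normalisation, the same expression is the density of $(h,\xi)$ on $\Z^S\times[0,1)$. The conditional law of $h$ given $\xi$ is therefore $\nu_\xi$. We have
\[
\frac\kappa2(h_B-s)^2=\frac{\kappa}{2|B|}\sum_{x\in B}(h_x-s)^2-\frac{\kappa}{2|B|^2}\sum_{\{x,y\}\subset B}(h_x-h_y)^2.
\]
By assumption, $V_{xy}(a)-\kappa a^2/(2|B|^2)$ is still convex for $x,y\in B$. Hence the FKG inequality applies to $\nu_s$. This is the only place where the long bonds are essential.

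Put $m_x(s):=\nu_s(h_x)$. Then $m_x'(s)=\kappa\Cov_{\nu_s}[h_x,h_B]\geq0$. The map $h\mapsto h+1$ sends $\nu_s$ to $\nu_{s+1}$, so $m_x(s+1)=m_x(s)+1$. This proves the first statement.

Since $h_B=\frac1n\sum_ih_{B_i}$ and all conditional covariances are non-negative,
\[
\frac1{n^2}\sum_{i=1}^n\E\big[\Var[h_{B_i}\mid\xi]\big]\leq\E\big[\Var[h_B\mid\xi]\big]\leq\E\big[(h_B-\xi)^2\big]=\frac1\kappa.\qedhere
\]
\end{proof}

We now make the notion of crossing quantitative.

\begin{definition}[Crossing defect]
Let $\Phi:\R\to\R$ be the function which equals $a^2$ at the integers and is affine between consecutive integers. For a function $g$ on $B$ and a partition of $B$ into sets $B_1,\dots,B_n$ of equal size, the \emph{crossing defect} is
\[
\Delta_B(g):=\frac1n\sum_{i=1}^n\Phi(g_{B_i})-\Phi(g_B).
\]
\end{definition}

The function $\Phi$ is even and convex. It equals $a^2+\{a\}(1-\{a\})$, where $\{a\}$ is the fractional part of $a$. In particular,
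\begin{equation}\label{eq:Phi}
\max(|a|,a^2)\leq\Phi(a)\leq a^2+\min\big(|a|,\tfrac14\big).
\end{equation}
Since $\Phi(a+1)=\Phi(a)+2a+1$, the defect does not change when an integer is added to $g$. It vanishes whenever all the averages $g_{B_i}$ lie in one interval $[k,k+1]$ with $k\in\Z$.

\begin{lemma}[Non-crossing]\label{lem:cross}
Let $B$, $\kappa$ and $B_1,\dots,B_n$ be as in Lemma~\ref{lem:aux}. Let $h$ and $h'$ be independent samples from the same gradient model. Then
\[
\E[\Delta_B(h-h')]\leq2\sigma+\sigma^2,\qquad\sigma:=\sqrt{2n/\kappa}.
\]
\end{lemma}

\begin{proof}
Construct $(h,\xi)$ and $(h',\xi')$ independently as in Lemma~\ref{lem:aux}, and put $g:=h-h'$. Write $g_{B_i}=a_i+\eta_i$, where
\[
a_i:=\frac1{|B_i|}\sum_{x\in B_i}\big(m_x(\xi)-m_x(\xi')\big).
\]
The second part of Lemma~\ref{lem:aux} gives $\frac1n\sum_i\E[\eta_i^2]\leq\sigma^2$.

Suppose that $\xi\geq\xi'$. Then $\xi'\leq\xi\leq\xi'+1$, so the first part of Lemma~\ref{lem:aux} gives $a_i\in[0,1]$ for every $i$. Since $\Phi(g_B)\geq g_B=\frac1n\sum_ig_{B_i}$, we have
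\[
\Delta_B(g)\leq\frac1n\sum_{i=1}^n\big(\Phi(g_{B_i})-g_{B_i}\big).
\]
If a real number $t$ is at distance $r$ from $[0,1]$, then $\Phi(t)-t=\Phi(r)+r\leq r^2+2r$. The distance from $g_{B_i}$ to $[0,1]$ is at most $|\eta_i|$. Therefore
\[
\Delta_B(g)\leq\frac1n\sum_{i=1}^n\big(2|\eta_i|+\eta_i^2\big).
\]
The same bound holds when $\xi<\xi'$, by exchanging the two samples. Now take expectations and apply the Cauchy--Schwarz inequality.
\end{proof}

A \emph{dyadic cube} of side $2^j$ is a set $2^jz+\{0,\dots,2^j-1\}^d$ with $z\in\Z^d$.

\begin{proposition}\label{prop:sum}
Let $Q\subset S$ be a dyadic cube of side $2^l$. For $0\leq k\leq l$, let $\mathcal D_k$ be the set of dyadic subcubes of $Q$ of side $2^k$. If $g$ is the difference of two independent samples from a gradient model on $S$, then
\begin{equation}\label{eq:telescope}
\E\Big[\frac1{|\mathcal D_k|}\sum_{B\in\mathcal D_k}\Phi(g_B)-\Phi(g_Q)\Big]\leq D_k.
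\end{equation}
In particular,
\begin{equation}\label{eq:osc}
\frac1{|Q|}\sum_{x\in Q}\E\big[(g_x-g_Q)^2\big]\leq D_0+\tfrac14.
\end{equation}
\end{proposition}

\begin{proof}
Partition each dyadic cube into its $2^d$ children. The random variable in~\eqref{eq:telescope} is the telescoping sum
\[
\sum_{j=k+1}^l\frac1{|\mathcal D_j|}\sum_{B\in\mathcal D_j}\Delta_B(g).
\]
Lemma~\ref{lem:cross} applies to each $B\in\mathcal D_j$ with $n=2^d$ and $\kappa=\kappa_j$. This proves~\eqref{eq:telescope}. Each application concerns the same law of $g$, so there is no need to share the coupling between different cubes.

For~\eqref{eq:osc}, take $k=0$ and use that $\Phi(g_x)=g_x^2$ and $\Phi(g_Q)\leq g_Q^2+\frac14$.
\end{proof}

\section{Uniform localisation in the mean}

We first note that a boundary condition is a special case of a gradient model.

\begin{lemma}\label{lem:embed}
Let $h$ and $h'$ be independent samples from a $J$-convex measure on $\Z^\Lambda$. Extend $g:=h-h'$ by zero outside $\Lambda$. Then~\eqref{eq:telescope} and~\eqref{eq:osc} hold for every dyadic cube $Q$.
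\end{lemma}

\begin{proof}
Choose a finite set $S\supset\Lambda\cup Q$ and a vertex $o\in S\setminus\Lambda$. Keep the potentials $V_{xy}$ inside $\Lambda$. Give each pair in $S\setminus\Lambda$ the potential which vanishes at zero and is infinite elsewhere. For $x\in\Lambda$ and $y\in T:=S\setminus(\Lambda\cup\{o\})$, put
\[
V_{xy}(a):=\tfrac12J(x-y)a^2,\qquad V_{xo}(a):=U_x(a)-\sum_{y'\in T}V_{xy'}(a).
\]
The potential $V_{xo}$ is $J(x-o)$-convex, so these potentials define a gradient model on $S$. Its representative with $h_o=0$ vanishes outside $\Lambda$ and has the given law on $\Lambda$. Now apply Proposition~\ref{prop:sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Consider the maximal dyadic cubes in which $\Lambda$ has density greater than $\frac12$. They cover $\Lambda$, because a single point of $\Lambda$ has density one and $\Lambda$ is finite. In the parent of such a cube, the density lies in $(2^{-d-1},\frac12]$. Let $\mathcal Q$ be the family of maximal cubes among these parents. Its members are disjoint, they cover $\Lambda$, and their total volume is at most $2^{d+1}|\Lambda|$.

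Fix $Q\in\mathcal Q$, and let $g$ be as in Lemma~\ref{lem:embed}. Since $g$ vanishes on at least half of $Q$, the Cauchy--Schwarz inequality gives $g_Q^2\leq\frac1{2|Q|}\sum_{x\in Q}g_x^2$. By~\eqref{eq:osc},
\[
\sum_{x\in Q\cap\Lambda}\Var_\mu[h_x]=\frac12\sum_{x\in Q}\E[g_x^2]\leq\sum_{x\in Q}\E\big[(g_x-g_Q)^2\big]\leq\big(D_0+\tfrac14\big)|Q|.
\]
Summing over $Q\in\mathcal Q$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
For finitely supported functions $f$ and $f'$ on $\Z^d$, write
\[
\mathcal E(f,f'):=\sum_{\{x,y\}}J(x-y)(f_x-f_y)(f'_x-f'_y).
\]

We begin with the first and third statements. Fix $n$ and integers $1\leq r_1<\dots<r_n$. Put $Q_i:=\{x:\|x\|\leq r_i\}$ and $\Lambda:=Q_n$. Allow only the configurations
\[
h=\sum_{i=1}^ns_i1_{Q_i},\qquad s\in\{0,1\}^n.
\]
This set is defined by constraints of the forms $h_x=h_y$, $h_x-h_y\in\{0,1\}$ and $h_x\in\{0,1\}$, each of which is a convex potential. Give an allowed configuration the energy $\frac12\mathcal E(h-a,h-a)$, where $a:=\frac12\sum_i1_{Q_i}$. The resulting measure is $J$-convex. Up to a constant, the energy equals
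\[
\frac14\sum_{i<j}(2s_i-1)(2s_j-1)\,\mathcal E(1_{Q_i},1_{Q_j}),
\]
and for $i<j$ we have
\[
\mathcal E(1_{Q_i},1_{Q_j})=\sum_{x\in Q_i,\ y\notin Q_j}J(x-y)\leq C\,r_i^d\,(r_j-r_i)^{-\alpha}.
\]
When these coefficients tend to zero, the $s_i$ converge to independent fair bits. The variance at every point of $Q_1$ then tends to $n/4$. For any $\alpha>0$ this is achieved by letting the radii increase quickly enough, which proves the third statement. If $\alpha>d$, then it is achieved by taking $r_i=(n+i)N$ and $N\to\infty$. In that case $|Q_1|\geq2^{-d}|\Lambda|$, which proves the first statement.

For the second statement, let $A$ be the matrix of $\mathcal E$ on functions supported in $\Lambda$. For $\lambda\in\R^\Lambda$, let $\mu_\lambda$ be the measure on $\Z^\Lambda$ proportional to $\exp[-\frac12\langle h,Ah\rangle+\langle\lambda,h\rangle]$. If $k\in\Z^\Lambda$, then $\mu_{\lambda+Ak}$ is the translate of $\mu_\lambda$ by $k$. Hence $\lambda\mapsto\mu_\lambda(h)-A^{-1}\lambda$ is periodic with respect to the lattice $A\Z^\Lambda$. Its Jacobian is $\Cov_{\mu_\lambda}-A^{-1}$, which therefore has mean zero over a period. So some field $\lambda$ satisfies
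\[
\sum_{x\in\Lambda}\Var_{\mu_\lambda}[h_x]\geq\sum_{x\in\Lambda}A^{-1}(x,x).
\]
The matrix $A^{-1}$ is the Green function of the walk with rates $J$, killed on leaving $\Lambda$. As $p\to0$, the symbol $\sum_zJ(z)(1-\cos p\cdot z)$ is $O(|p|)$ if $d=1$, and $O(|p|^2\log(1/|p|))$ if $d=2$. The walk is thus recurrent by the Chung--Fuchs criterion~\cite{Sp}. It follows that the mean of $A^{-1}(x,x)$ over a large cube $\Lambda$ is arbitrarily large.
\end{proof}

\section{Absence of rough phases}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
For a finite set $\Lambda$, define
\[
X^\Lambda_x:=h_x-\int h'_x\,\gamma_\Lambda(dh',h),\qquad v(\Lambda,x):=\mu\big((X^\Lambda_x)^2\big).
\]
The variable $X^\Lambda_x$ depends only on the gradient of $h$. The number $v(\Lambda,x)$ is the $\mu$-average of the variance of $h_x$ under $\gamma_\Lambda$. Each measure $\gamma_\Lambda(\cdot,b)$ is $J$-convex, so Theorem~\ref{thm:uniform} gives
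\begin{equation}\label{eq:v}
\sum_{x\in\Lambda}v(\Lambda,x)\leq C_J|\Lambda|.
\end{equation}

Let $\mathcal G_\Lambda\subset L^2(\mu)$ be the closed subspace of functions of the height differences between vertices outside $\Lambda$. By the Gibbs property, $X^\Lambda_x$ is orthogonal to $\mathcal G_\Lambda$. If $\Lambda\subset\Lambda'$, then $X^{\Lambda'}_x-X^\Lambda_x\in\mathcal G_\Lambda$. Consequently
\begin{equation}\label{eq:orth}
\|X^{\Lambda'}_x-X^\Lambda_x\|_2^2=v(\Lambda',x)-v(\Lambda,x),
\end{equation}
and $v$ is increasing in the domain. By translation invariance, $v(\Lambda,0)\leq v(\Lambda',x)$ whenever $\Lambda+x\subset\Lambda'$. Applying~\eqref{eq:v} to larger and larger cubes $\Lambda'$, we obtain $v(\Lambda,0)\leq C_J$ for every $\Lambda$.

By~\eqref{eq:orth}, the variables $X^\Lambda_x$ converge in $L^2(\mu)$ as $\Lambda\uparrow\Z^d$, and the limit $\phi_x$ does not depend on the exhaustion. The field $\phi$ is therefore stationary, and $\mu(\phi_x^2)\leq C_J$.

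Choose an exhaustion $(\Lambda_r)$ along which $X_0^{\Lambda_r}$ converges almost surely, and put
\[
O(h):=\lim_{r\to\infty}\int h'_0\,\gamma_{\Lambda_r}(dh',h).
\]
This limit is unaffected by changing finitely many heights, and $O(h+k)=O(h)+k$ for $k\in\Z$. It is thus a height offset variable in the sense of~\cite{S}. The function $h-\lfloor O(h)\rfloor$ depends only on the gradient of $h$, and this choice of representative commutes with resampling in any finite set. Its law is therefore a Gibbs measure whose image is $\mu$. This proves the first statement.

For the second statement, we first show that $\|\phi_Q\|_2\to0$ as the cube $Q$ grows. By the mean ergodic theorem, $\phi_Q$ converges in $L^2(\mu)$ to the projection $W$ of $\phi_0$ onto the translation-invariant functions. Fix a finite set $\Lambda$. We have $\phi_x\in\mathcal G_\Lambda$ for every $x\notin\Lambda$, and hence $W\in\mathcal G_\Lambda$. So $W$ is orthogonal to $X_0^\Lambda$ for every $\Lambda$, and $\|W\|_2^2=\mu(W\phi_0)=0$.

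Now let $Q$ be a dyadic cube of side at least $2^k$. Sample $h$ from $\mu$, sample $h'$ from $\gamma_\Lambda(\cdot,h)$, and put $g:=h-h'$. Given the heights outside $\Lambda$, the functions $h$ and $h'$ are independent samples from the same $J$-convex measure. By Lemma~\ref{lem:embed},
\[
\frac1{|\mathcal D_k|}\sum_{B\in\mathcal D_k}\E[\Phi(g_B)]\leq D_k+\E[\Phi(g_Q)].
\]
Jensen's inequality, conditionally on $h$, gives $\E[\Phi(g_B)]\geq\mu(\Phi(X^\Lambda_B))$. We also have $\E[g_Q^2]=2\|X^\Lambda_Q\|_2^2$. Let $\Lambda\uparrow\Z^d$, and use~\eqref{eq:Phi} and the stationarity of $\phi$. For any cube $B$ of side $2^k$, this yields
\[
\mu(\Phi(\phi_B))\leq D_k+\sqrt2\,\|\phi_Q\|_2+2\|\phi_Q\|_2^2.
\]
The last two terms vanish as $Q$ grows. The lower bound in~\eqref{eq:Phi} completes the proof.
\end{proof}

\section{Flat states and their hull functions}

This section proves Theorem~\ref{thm:flat}. We construct the measure on tori, identify the offset, and then derive the monotonicity of the hull function from Lemma~\ref{lem:aux}.

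\begin{proof}[Construction of $\mu$ and proof of the first statement]
Let $N\geq2$ be a power of two, and put $u^N:=\lfloor Nu\rfloor/N$ coordinatewise. Consider the functions $h:\Z^d\to\Z$, modulo constants, for which $\tilde h^N_x:=h_x-u^N\cdot x$ is $N\Z^d$-periodic. Let $Q:=\{0,\dots,N-1\}^d$. Let $\mu_N$ be the probability measure on these functions with energy
\[
\sum_{x\in Q}\sum_{i=1}^dV_i(h_{x+e_i}-h_x)+\frac14\sum_{x\in Q}\sum_{z\neq0}J(z)\big(\tilde h^N_{x+z}-\tilde h^N_x\big)^2.
\]
The function $\lfloor u^N\cdot x\rfloor$ has finite energy because $u$ is admissible. A configuration is determined by its restriction to $Q$. Each non-constant term of the energy is a convex function of a difference of two heights in $Q$. The quadratic terms for a pair $\{x,y\}\subset Q$ have total second derivative $\sum_{w\in\Z^d}J(x-y+Nw)\geq J(x-y)$. Thus $\mu_N$ is a gradient model on $Q$, and likewise on any translate of $Q$.

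The measure $\mu_N$ is translation-invariant. The variables $\tilde h^N_x-\tilde h^N_Q$ therefore all have the same law, and they have mean zero. By~\eqref{eq:osc}, their common variance is at most $\frac12(D_0+\frac14)$. Hence
\begin{equation}\label{eq:torus}
\mu_N\big((\tilde h^N_x-\tilde h^N_y)^2\big)\leq2D_0+\tfrac12\qquad\text{for all }x,y\in\Z^d.
\end{equation}
It follows that $\mu_N$ converges weakly along a subsequence to a translation-invariant measure $\mu$ on $\Z^{\Z^d}/\Z$. The limit satisfies the first statement by Fatou's lemma. Since $J$ is summable, it is supported on $\Omega_u/\Z$.

We check the Gibbs property. Fix a finite set $\Lambda$ and a vertex $o\notin\Lambda$. For large $N$, condition $\mu_N$ on the height differences outside $\Lambda+N\Z^d$. The conditional law of $(h_x-h_o)_{x\in\Lambda}$ is a continuous function of finitely many parameters, namely:
\begin{enumerate}
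\item The slope $u^N$ and the coefficients of the quadratic terms,
\item The differences $h_y-h_o$ for $y$ adjacent to $\Lambda$,
\item The fields $\sum_{y\notin\Lambda+N\Z^d}J(x-y)(\tilde h^N_y-\tilde h^N_o)$ for $x\in\Lambda$.
\end{enumerate}
The kernel $\gamma_\Lambda$ is the same function of the corresponding infinite-volume parameters. The deterministic parameters converge. By~\eqref{eq:torus} and summability of $J$, the tails of the series defining the fields are small in $L^2$, uniformly in $N$. The fields therefore converge in law jointly with the configuration. Passing to the limit gives $\mu\gamma_\Lambda=\mu$.
\end{proof}

\begin{proof}[Proof of the second statement]
Let $\tau_x$ be the unitary operator on $L^2(\mu)$ induced by $h\mapsto h_{\cdot+x}$. Put $\psi_x:=h_x-h_0-u\cdot x$. These variables are bounded in $L^2(\mu)$, and $\tau_x\psi_y=\psi_{x+y}-\psi_x$. Since $B_r$ is symmetric, $\psi_{B_r}=h_{B_r}-h_0$.

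Let $Y$ be a weak limit point of $\psi_{B_r}$. We have $\tau_x\psi_{B_r}=\psi_{B_r+x}-\psi_x$, and $\|\psi_{B_r+x}-\psi_{B_r}\|_2\to0$. Therefore
\[
\tau_xY=Y-\psi_x.
\]
Thus $\psi_{B_r}=Y-|B_r|^{-1}\sum_{x\in B_r}\tau_xY$. By the mean ergodic theorem this converges in norm, necessarily to $Y$. So $\Theta=h_0+Y$, and the offset of $h_{\cdot+x}$ is $h_x+\tau_xY=\Theta+u\cdot x$.
\end{proof}

\begin{proof}[Proof of the third statement]
Along a subsequence, $\Theta$ is the almost sure limit of the averages $h_{B_r}$. It is therefore a height offset variable. As in the proof of Theorem~\ref{thm:smooth}, the normalisation $\Theta\in[0,1)$ produces a Gibbs measure. Define $f(s):=\mu(h_0\mid\Theta=s)$ for $s\in[0,1)$, and extend it by $f(s+1)=f(s)+1$. The function $f(s)-s$ is periodic, and $f(\Theta)-\Theta$ is the conditional expectation of $h_0-\Theta$ given $\Theta$ modulo one. Translation invariance and the second statement now give $\mu(h_x\mid\Theta)=f(\Theta+u\cdot x)$.

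It remains to show that $f$ has a non-decreasing version. For an integrable random variable $R$ and a continuous compactly supported function $\chi\geq0$, put
\[
M_R(\chi):=\E\sum_{k\in\Z}\chi(R+k),\qquad M^*_R(\chi):=\E\sum_{k\in\Z}k\,\chi(R+k).
\]
We view $M_R$ as a periodic measure on $\R$. Take $R=Y=\Theta-h_0$ and substitute $k=h_0+l$. This gives
\[
M_Y^*(\chi)=\mu\Big(\sum_{l\in\Z}(h_0+l)\chi(\Theta+l)\Big)=\int f\chi\,dM_Y.
\]

Next apply Lemma~\ref{lem:aux} to $\mu_N$ for large $N$, with $B=B_r$, where $r=2^{j-1}-1$, and with $\kappa=4^{-d}\kappa_j$. For $R=\xi-h_0$, the same substitution gives $M_R^*(\chi)=\int m_0\chi\,dM_R$. The function $m_0$ is non-decreasing. Hence, if $\chi$ is supported in $(-\infty,t)$ and $\chi'$ in $(t,\infty)$, then
\begin{equation}\label{eq:mono}
M_R^*(\chi)\,M_R(\chi')\leq M_R^*(\chi')\,M_R(\chi).
\end{equation}
Let $N\to\infty$ along the chosen subsequence, and then let $j\to\infty$. Since $\kappa_j\to\infty$, the variable $R=h_{B_r}-h_0+Z/\sqrt\kappa$ converges in law to $Y$. It stays bounded in $L^2$ by~\eqref{eq:torus}. The sums defining $M_R$ and $M_R^*$ are continuous functions of $R$ of at most linear growth, so~\eqref{eq:mono} also holds for $R=Y$.

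This means that for each $t$, the $M_Y$-essential supremum of $f$ on $(-\infty,t)$ is at most its essential infimum on $(t,\infty)$. Taking all rational $t$, we see that $f$ is non-decreasing on a periodic set of full $M_Y$-measure. Extending $f$ from this set by suprema gives the required version.
\end{proof}

\end{document}
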